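\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}[1]{\mathbf{#1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\To}{\longrightarrow}
\newcommand{\ul}{\underline}
\newcommand{\lo}{\otimes^{L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\md}{mod}

\begin{document}

\title[$K$-theory from homotopy categories]{$K$-theory from homotopy categories: the group $K_1$ and the theorem of the heart}
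\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct two Frobenius categories with equivalent triangulated stable
categories and non-isomorphic $K_1$, and show that no group $K_n$, $n\geq1$, is
a triangulated invariant. We also prove the theorem of the heart for derivator
$K$-theory, which gives Maltsiniotis's comparison conjecture for all abelian
categories.
\end{abstract}
\maketitle

\section*{Introduction}

The group $K_0$ of a stable Waldhausen category $\C C$ depends only on the
triangulated category $\Ho\C C$. Muro and Tonks \cite{MT} presented the $1$-type
of the spectrum $K\C C$, and hence the group $K_1\C C$, in terms of the objects,
weak equivalences and cofiber sequences of $\C C$. Muro \cite{Mu} deduced from
this presentation that $K_1\C C$ can be computed from the derivator of $\C C$,
that is, from the homotopy categories of finite diagrams in $\C C$. One may then
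ask whether $\Ho\C C$ alone determines $K_1$, and whether the derivator computes
the higher $K$-groups.

In this paper we answer the first question in the negative and, for abelian
categories, the second in the affirmative.

To a field $k$ of characteristic $3$ with a derivation $D$ we attach a Frobenius
category $\C E_D$, regarded as a Waldhausen category by means of its stable
equivalences. These categories have the following properties (Theorem
\ref{main}).
\begin{itemize}
\item The triangulated category $\Ho\C E_D$ is \emph{independent of $D$}. It is
the singularity category of three concurrent lines in the plane, and it has
eight indecomposable objects.
\item The group $K_1\C E_D$ \emph{depends on $D$}, through the formula
$$K_1\C E_D\;\cong\;\Z^2\oplus(k^\times)^2\oplus
k/\{D(a)/a\,;\,a\in k^\times\}.$$
\end{itemize}
For a suitable $D$ the last summand vanishes, and then $K_1\C E_D$ and
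$K_1\C E_0$ are not isomorphic even as abstract groups.

Schlichting \cite{Sc} found the first two models of one triangulated category
with different $K$-theories. They are distinguished by $K_4$, and their groups
$K_1$ agree. Muro, Tonks and Witte \cite{MTW} showed that the known candidates
for the $K_1$ of a triangulated category differ in general from the $K_1$ of a
model. Our examples show that no candidate can work. With some easier variants of
Schlichting's example they imply that $K_0$ is the only triangulated invariant
among the groups $K_n$, $n\geq0$.

Maltsiniotis \cite{Ma} defined the $K$-theory of a triangulated derivator and
conjectured that for the bounded derivator of an exact category it agrees with
Quillen's. Agreement is known for $K_0$ and $K_1$ \cite{Ma,Mu}, and the comparison
map is onto on $K_2$ \cite{Ra}. For abelian categories Garkusha \cite{Ga} showed
that it is split injective. For general Waldhausen categories it is not an
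equivalence \cite{MR}. We prove that the derivator $K$-theory of an
$\infty$-category $\mathcal C$ is
$$\bigl|\,[q]\mapsto K\Fun(\sk_2\Delta^q,\mathcal C)\,\bigr|,$$
and we deduce from Barwick's theorem of the heart \cite{Ba} that the comparison
map is an equivalence whenever $\mathcal C$ has a bounded $t$-structure (Theorem
\ref{heart}). The conjecture therefore holds in all degrees for every abelian
category.

To identify the triangulations of the categories $\Ho\C E_D$ we encode them by
Hochschild cohomology classes, following Heller \cite{He}, Amiot \cite{Am} and
Muro \cite{Mu2}. The derivation $D$ changes this class, and a trace argument shows
that the change has no effect on triangles. Derivations of a large field were used
earlier by Rizzardo and Van den Bergh \cite{RV} to produce non-unique
enhancements. Our construction uses characteristic $3$, and we do not know whether
there is a counterexample for $K_1$ in characteristic zero.

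\section{The Frobenius categories $\C E_D$ and their $K_1$}\label{one}

We first describe a way of twisting graded rings by a derivation. We write
$\F=\F_3$. Unadorned tensor products are taken over $\F$, modules are right
modules, and graded vector spaces are bounded below. We fix a field $k$ of
characteristic $3$ and a derivation $D\colon k\to k$.

\begin{defn}\label{twist}
Let $U$ be the divided power algebra over $\F$, with basis $\theta_n$, $n\geq0$,
where $\theta_n$ has degree $n$ and
$\theta_m\theta_n=\binom{m+n}{n}\theta_{m+n}$. It acts on tensor products by
$\theta_n(e\otimes e')=\sum_{i+j=n}\theta_ie\otimes\theta_je'$. The \emph{twist}
of a graded $U$-module $E$ is the $k$-bimodule
$$E^D=\prod_jk\otimes E_j,\qquad
(ae)b=\sum_{n\geq0}aD^n(b)\,\theta_ne,\qquad a,b\in k,\;e\in E.$$
The functor $E\mapsto E^D$ is exact. There is a natural pairing
\begin{equation}\label{pair}
E^D\otimes E'^D\To(E\otimes E')^D,\qquad
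ae\otimes be'\mapsto\sum_{n\geq0}aD^n(b)\,(\theta_ne\otimes e'),
\end{equation}
which is associative by the Leibniz rule.

Let $v$ be a variable of degree $1$. The \emph{standard action} of $U$ on a graded
$\F[v]$-module $E$ is given by
$$\sum_{n\geq0}t^n\theta_ne=(1+tv)^{-j}e,\qquad e\in E_j.$$
It is preserved by $\F[v]$-linear and $\F[v]$-bilinear maps of degree zero. Hence
a graded $\F[v]$-algebra $A$ gives a ring $A^D$ containing $A$, and a graded
$A$-module $E$ gives an $A^D$-module $E^D$.
\end{defn}

We apply this construction to the graded ring of three concurrent lines,
$$R=\F[u,v]/(f),\qquad f=v^3-u^2v=\prod_{c\in\F}(v-cu).$$
Its normalization is $V=\prod_{c\in\F}\F[x]$, where $u=x$ and $v=(cx)_{c\in\F}$.
The subring $R\subset V$ consists of the triples whose constant terms are equal
and whose linear terms add up to zero.

We have $V^D=\prod_cV_c$, where $V_c$ is the ring of series $\sum_{j\geq0}a_jx^j$,
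$a_j\in k$, with
\begin{equation}\label{rule}
xb=bx-cD(b)x^2+c^2D^2(b)x^3-\cdots,\qquad b\in k.
\end{equation}
This is a local domain whose non-zero one-sided ideals are the ideals
$x^jV_c=V_cx^j$. For $c=0$ it is $k[[x]]$, and otherwise it is a ring of formal
pseudodifferential operators. The subring $R^D\subset V^D$ is defined by the same
two conditions as $R\subset V$.

The ring $R^D$ is complete for the degree filtration, and its associated graded
ring is the commutative one-dimensional Gorenstein ring $k\otimes R$. Therefore
$R^D$ is local and noetherian, and has injective dimension at most $1$ on both
sides, see \cite{LV}.

\begin{defn}
The category $\C E_D$ is the category of maximal Cohen--Macaulay $R^D$-modules,
that is, of submodules of finitely generated free modules. It is a Frobenius
category whose projective objects are the free modules \cite{Bu}. We write
$\C E_0$ in the case $D=0$, where the ring is $k[[u,v]]/(f)$.
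\end{defn}

We always regard a Frobenius category $\C E$ as a Waldhausen category with the
inflations as cofibrations and the stable isomorphisms as weak equivalences. Then
$\Ho\C E$ is the stable category, with its usual triangulation. If $\C E$ consists
of the maximal Cohen--Macaulay modules over a noetherian ring $S$ of finite
injective dimension on both sides, the fibration and resolution theorems give an
exact sequence
\begin{equation}\label{loc}
\cdots\to K_n(S)\To G_n(S)\To K_n\C E\To K_{n-1}(S)\To G_{n-1}(S)\to\cdots,
\end{equation}
see \cite{Wa,Sc,Sc2,Qu}. Here $G_*(S)$ is the $K$-theory of finitely generated
modules.

\begin{thm}\label{main}
Let $D$ be any derivation of a field $k$ of characteristic $3$.
\begin{enumerate}
\item The triangulated categories $\Ho\C E_D$ and $\Ho\C E_0$ are equivalent.
\item There is an isomorphism
$K_1\C E_D\cong\Z^2\oplus(k^\times)^2\oplus k/L_D$, where
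$L_D=\{D(a)/a\,;\,a\in k^\times\}$.
\end{enumerate}
\end{thm}

The proof of (1) occupies Sections \ref{three} and \ref{four}.

\begin{proof}[Proof of (2)]
Since $x^2V^D\subset R^D$, the powers of $x$ form an Ore set in $R^D$. The
localization is the product $Q=\prod_cQ_c$ of the skew fields $Q_c=V_c[x^{-1}]$,
and the finitely generated torsion modules are those of finite length. Quillen's
localization and d\'evissage theorems \cite{Qu} give an exact sequence
$$K_1(k)\To G_1(R^D)\To\prod_c(Q_c^\times)^{ab}\To\Z,$$
where the last map is the sum of the valuations. The first map is zero, because it
factors through the transfer $K_1(k)\to G_1(k[[x]])$ for the branch $c=0$. The
group $K_1(R^D)$ is generated by units, and $K_0(R^D)=\Z$ injects into $G_0(R^D)$.
By \eqref{loc}, $K_1\C E_D$ is the group of elements of $Q^\times$ of total
valuation zero, modulo $(R^D)^\times$ and the commutator subgroup of $Q^\times$.

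The subgroup $1+x^2V^D$ lies in $(R^D)^\times$. An element of
$Q_c^\times/(1+x^2V_c)$ can be written uniquely as $a_c(1+b_cx)x^{n_c}$ with
$a_c\in k^\times$, $b_c\in k$ and $n_c\in\Z$. By \eqref{rule} the elements $1+bx$
are central in this group, and
$$xax^{-1}=a\Bigl(1-c\,\frac{D(a)}{a}\,x\Bigr).$$
Its abelianization is therefore $k^\times\oplus k/cL_D\oplus\Z$. The units of
$R^D$ give the triples with all $n_c=0$, all $a_c$ equal and $\sum_cb_c=0$. The
formula follows.
\end{proof}

\begin{rem}
The relation which depends on $D$ is visible in the presentation of \cite{MT}. Use
the equivalent model of bounded complexes of finitely generated $R^D$-modules,
where the weak equivalences are the maps with perfect cone. Left multiplication by
$(a,xax^{-1},a)$ is an automorphism of the cofiber sequence
$V_c\stackrel{x}{\rightarrowtail}V_c\twoheadrightarrow k$. By relation (7) of that
presentation, the automorphism $xax^{-1}a^{-1}$ of $V_c$ and the automorphism $a$
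of $k$ have the same class. This class is zero, as we see by taking $c=0$.
\end{rem}

\begin{cor}\label{k1}
There are two Frobenius categories whose stable categories are equivalent as
triangulated categories and whose groups $K_1$ are not isomorphic.
\end{cor}

\begin{proof}
Let $k_0=\F$. Given $k_i$ with a derivation $D$, let $k_{i+1}$ be the field of
rational functions over $k_i$ in variables $s_b$, $b\in k_i$, and put
$D(s_b)=bs_b$. The union $k$ of these fields satisfies $L_D=k$. Since $k^\times$
has no $3$-torsion, neither has $K_1\C E_D$. On the other hand $K_1\C E_0$ contains
the additive group of $k$.
\end{proof}

In particular the triangulated category determines neither the stable quadratic
module of \cite{MT} nor the target of the universal determinant functor of
\cite{MTW}. The next result combines Corollary \ref{k1} with the examples in
Appendix \ref{app}.

\begin{cor}\label{all}
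For every $n\geq1$ there are two Frobenius categories whose stable categories are
equivalent as triangulated categories and whose groups $K_n$ are not isomorphic.
\end{cor}

\section{The theorem of the heart for derivator $K$-theory}

This section is independent of the others. We write $P_nY$ for the $n$-type of a
space $Y$, and $\iota\,\mathcal C$ for the maximal $\infty$-groupoid of an
$\infty$-category $\mathcal C$.

\begin{defn}
Let $\mathcal C$ be a small pointed $\infty$-category with finite colimits, with
Waldhausen $K$-theory space $K\mathcal C=\Omega|\iota S_\bullet\mathcal C|$. For
$n\geq1$ we put
$$K^{(n)}\mathcal C=\Omega\bigl|\,[m]\mapsto P_n\,\iota S_m\mathcal C\,\bigr|.$$
The \emph{comparison map} $K\mathcal C\to K^{(n)}\mathcal C$ is induced by
truncation.
\end{defn}

The space $P_1\iota S_m\mathcal C$ is the nerve of the groupoid of isomorphisms in
$\Ho S_m\mathcal C$. Hence $K^{(1)}\mathcal C$ is the $K$-theory of the derivator
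$I\mapsto\Ho\Fun(I,\mathcal C)$ in the sense of Maltsiniotis and Garkusha, with its
usual comparison map \cite{Ma,Ga,CN}. In general $K^{(n)}\mathcal C$ is the
$K$-theory of the $n$-derivator of $\mathcal C$ defined by Raptis \cite{Ra}.

Let $T_n^\bullet$ be the cosimplicial space $[q]\mapsto|\sk_{n+1}\Delta^q|$. Each
$T_n^q$ is $n$-connected, and $T^0_n$ is a point. We regard these spaces as
$\infty$-groupoids, so $\Fun(T_n^q,\mathcal C)$ is an $\infty$-category of local
systems.

\begin{thm}\label{formula}
There is a natural equivalence
$$\bigl|\,[q]\mapsto K\Fun(T_n^q,\mathcal C)\,\bigr|\;\simeq\;K^{(n)}\mathcal C,$$
whose restriction to $q=0$ is the comparison map.
\end{thm}

The left-hand side is analogous to Weibel's homotopy $K$-theory, with skeleta of
simplices in place of affine spaces. The proof needs the corresponding formula for
Postnikov sections.

\begin{lem}\label{post}
For any space $Y$ there is a natural equivalence
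$|\Map(T_n^\bullet,Y)|\simeq P_nY$ under $Y$.
\end{lem}

\begin{proof}
Since $T^q_n$ is $n$-connected, the simplicial space $\Map(T_n^\bullet,P_nY)$ is
homotopically constant with value $P_nY$. This defines the map. Realization
commutes with taking homotopy fibers over a constant base, so we may replace $Y$ by
a fiber of $Y\to P_nY$. Then $Y$ is $n$-connected and we must show that the
realization is contractible.

The $q$th matching map of $\Map(T_n^\bullet,Y)$ is the restriction
$$\Map(\sk_{n+1}\Delta^q,Y)\To\Map(\sk_{n+1}\partial\Delta^q,Y).$$
For $q\geq n+2$ it is an isomorphism. For $q\leq n+1$ it is equivalent to
$Y\to\Map(S^{q-1},Y)$, which is surjective on components. Thus
$\Map(T_n^\bullet,Y)$ is a hypercovering of a point, and its realization is
contractible by \cite[Lemma 6.5.3.11]{Lu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
Colimits of local systems are computed pointwise, so
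$$\iota S_m\Fun(T_n^q,\mathcal C)\simeq\Map(T^q_n,\iota S_m\mathcal C),$$
naturally in $[m]$ and $[q]$. If we realize this bisimplicial space first in $q$,
Lemma \ref{post} gives $|P_n\iota S_\bullet\mathcal C|$. If we realize first in $m$
we get a simplicial pointed connected space, and for such an object the loop functor
commutes with realization.
\end{proof}

We recall Barwick's theorem of the heart \cite{Ba}, which has its origin in Neeman's
work \cite{Ne}. It states that if $\mathcal C$ is a small stable $\infty$-category
with a bounded $t$-structure and heart $\C A$, then the inclusion induces an
equivalence $K\C A\simeq K\mathcal C$.

\begin{thm}\label{heart}
Let $\mathcal C$ be a small stable $\infty$-category with a bounded $t$-structure and
heart $\C A$. For every $n\geq1$ the maps
$$K\C A\To K\mathcal C\To K^{(n)}\mathcal C$$
are equivalences.
\end{thm}

\begin{proof}
Let $T$ be a simply connected space. The pointwise $t$-structure on
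$\Fun(T,\mathcal C)$ is bounded because $T$ is connected. Its heart is $\Fun(T,\C A)$.
As $\C A$ is an ordinary category, a functor $T\to\C A$ is the same as a functor from
the fundamental groupoid of $T$, which is trivial. Hence the constant diagram functor
$\mathcal C\to\Fun(T,\mathcal C)$ is $t$-exact and an equivalence on hearts. By
Barwick's theorem it induces an equivalence in $K$-theory. Taking $T=T_n^q$, we see
that the simplicial space in Theorem \ref{formula} is homotopically constant.
\end{proof}

\begin{cor}
Maltsiniotis's comparison map from the Quillen $K$-theory of an exact category to the
$K$-theory of its bounded derivator is an equivalence whenever the bounded derived
category admits a bounded $t$-structure. This applies to all abelian categories, and
to vector bundles on a separated regular noetherian scheme.
\end{cor}

\begin{proof}
Apply Theorem \ref{heart} to the bounded derived $\infty$-category, whose $K$-theory
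is Quillen's by the Gillet--Waldhausen theorem.
\end{proof}

\begin{rem}
It follows that derivator $K$-theory of abelian categories satisfies Quillen's
localization and d\'evissage theorems. Moreover, Waldhausen's additivity theorem can
be applied in each degree of Theorem \ref{formula}. This gives
$K^{(n)}S_2\mathcal C\simeq K^{(n)}\mathcal C\times K^{(n)}\mathcal C$ for all $n$.
For $n=1$ and $\mathcal C$ stable this is due to Cisinski and Neeman \cite{CN}.
\end{rem}

\section{Triangulations and extensions of bimodules}\label{three}

Let $\C E$ be an $\F$-linear Krull--Schmidt Frobenius category with an object $G$ such
that every object is a summand of some $G^r$. Let $\Gamma$ and $\Pi$ be the
endomorphism rings of $G$ in $\C E$ and in $\Ho\C E$. The functors
$$h=\Hom(G,-),\qquad \ul h=h(-)\otimes_\Gamma\Pi$$
identify $\C E$ and $\Ho\C E$ with the categories of finitely generated projective
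modules over $\Gamma$ and $\Pi$. We write $\Pi^e=\Pi^{op}\otimes\Pi$ and consider the
complex of $\Pi$-bimodules
$$B=\Pi\lo_\Gamma\Pi.$$

Given a conflation $X\rightarrowtail Y\twoheadrightarrow Z$, the cokernel $N$ of
$hY\to hZ$ is a $\Pi$-module, and $0\to hX\to hY\to hZ$ is a projective resolution of
$N$ over $\Gamma$. Therefore
\begin{equation}\label{conf}
N\lo_\Pi B\;\simeq\;N\lo_\Gamma\Pi\;\simeq\;(\ul hX\to\ul hY\to\ul hZ).
\end{equation}
Every finitely presented $\Pi$-module arises in this way. For a conflation
$\Omega Z\rightarrowtail P\twoheadrightarrow Z$ with $P$ projective we have
$N=\ul hZ$ and $\ul hP=0$. It follows that the only homology of $B$ is $H_0B=\Pi$ and
$H_2B=M$, say, and that there is a natural isomorphism
$$\ul h\,\Omega Z\cong\ul hZ\otimes_\Pi M.$$
In particular $M$ is an invertible bimodule.

\begin{defn}
The \emph{class of $\C E$} is the $k$-invariant $\kappa\in\Ext^3_{\Pi^e}(\Pi,M)$ of the
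complex $B$. For a $\Pi$-module $N$ and an element $\alpha\in\Ext^i_{\Pi^e}(\Pi,M)$ we
denote by
$$\alpha_N\in\Ext^i_\Pi(N,N\otimes_\Pi M)$$
the image of $\alpha$ under $N\lo_\Pi-$.
\end{defn}

The following lemma is a form of Heller's parametrization of triangulations \cite{He},
compare \cite{Am,Mu2}.

\begin{lem}\label{heller}
The triangulated category $\Ho\C E$ is determined up to equivalence by the ring $\Pi$,
the bimodule $M$ and the classes $\kappa_N$ for finitely presented $\Pi$-modules $N$.
\end{lem}

\begin{proof}
The pair $(\Pi,M)$ determines the category and the functor $\Omega$. Consider a diagram
of finitely generated projective modules
$$P_0\otimes_\Pi M\stackrel{w}\To P_2\To P_1\stackrel{g}\To P_0,$$
and let $N$ be the cokernel of $g$. We claim that it is a distinguished triangle if and
only if $w$ factors through $N\otimes_\Pi M$ and the resulting sequence
$$0\to N\otimes_\Pi M\To P_2\To P_1\To P_0\To N\to0$$
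is exact and represents $\kappa_N$.

A distinguished triangle is isomorphic to the triangle of a conflation
$X\rightarrowtail Y\twoheadrightarrow Z$. Its map $\Omega Z\to X$ belongs to a morphism
from $\Omega Z\rightarrowtail P\twoheadrightarrow Z$ to this conflation which is the
identity on $Z$, and which therefore covers $\ul hZ\twoheadrightarrow N$. The condition
then follows from \eqref{conf} and its naturality.

Conversely, suppose that the condition holds, and complete $g$ to a distinguished
triangle with third term $P_2'$. Both $P_2$ and $P_2'$ are extensions of $\ker g$ by
$N\otimes_\Pi M$. They have the same class in
$\Ext^1_\Pi(\ker g,N\otimes_\Pi M)\cong\Ext^3_\Pi(N,N\otimes_\Pi M)$. An isomorphism
between these extensions is an isomorphism between the two triangles.
\end{proof}

We now look for changes of $\kappa$ which do not affect the classes $\kappa_N$. The
next lemma is of a kind familiar from the study of graded centers of stable module
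categories, compare \cite{Li}. In the lemma and its proof tensor products are taken
over $k$.

\begin{lem}\label{trace}
Let $\Lambda$ be a finite-dimensional symmetric $k$-algebra, let $I$ be the kernel of
the multiplication $\Lambda\otimes\Lambda\to\Lambda$, and let
$\zeta\colon\Lambda\to I$ be a bimodule map. Let $g\colon N'\to N$ be a map of
finite-dimensional modules. Suppose that $N$ is indecomposable and that $g$ is not a
split epimorphism. Then the composite
$$\varphi\colon N'\stackrel{g}\To N\xrightarrow{\,1\otimes\zeta\,}N\otimes_\Lambda I$$
factors through a projective module.
\end{lem}

\begin{proof}
Let $t\colon\Lambda\to k$ be a symmetrizing form, with dual bases $(e_i)$ and
$(e_i^*)$. For any vector space $W$ there is a bijection
$$\Hom_\Lambda(N',W\otimes\Lambda)\cong\Hom_k(N',W),\qquad
\chi\mapsto\overline\chi=(1\otimes t)\chi,$$
whose inverse sends $\psi$ to $n\mapsto\sum_i\psi(ne_i)\otimes e_i^*$.

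Regard $\varphi$ as a map to $N\otimes\Lambda$. Then $\overline\varphi(n)=g(n)z$ with
$z=(1\otimes t)\zeta(1)$. For every $\Lambda$-linear $g'\colon N\to N'$ the
endomorphism $gg'$ is nilpotent and commutes with multiplication by $z$, so
$\overline\varphi g'$ has trace zero. Under the trace pairing, the annihilator of
$\Hom_\Lambda(N,N')$ in $\Hom_k(N',N)$ is spanned by the maps
$$[\psi,a]\colon n\mapsto\psi(n)a-\psi(na),\qquad
\psi\in\Hom_k(N',N),\;a\in\Lambda.$$
Hence $\overline\varphi$ is a sum of such maps.

Let $\partial\colon N\otimes\Lambda\otimes\Lambda\to N\otimes_\Lambda I$ be the bar
differential, $\partial(n\otimes a\otimes b)=na\otimes b-n\otimes ab$. Its source is
free. The $\Lambda$-linear map $\chi(n)=\sum_i\psi(ne_i)\otimes a\otimes e_i^*$
satisfies $\overline{\partial\chi}=[\psi,a]$. Therefore $\varphi$ factors through
$\partial$.
\end{proof}

\begin{cor}\label{invisible}
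Let $\Pi$ be a finite-dimensional symmetric $\F$-algebra and let $M$ be an invertible
bimodule such that $\Pi\cong M[3]$ in the stable category of bimodules. Given
$\delta\in\Ext^1_{k^e}(k,k)$ and $\nu\in\Ext^2_{\Pi^e}(\Pi,M)$, consider the external
product
$$\delta\otimes\nu\in\Ext^3_{(k\otimes\Pi)^e}(k\otimes\Pi,k\otimes M).$$
Then $(\delta\otimes\nu)_N=0$ for every finitely generated $k\otimes\Pi$-module $N$.
\end{cor}

\begin{proof}
We may assume that $N$ is indecomposable and not projective, and we work in the stable
category of $k\otimes\Pi$-modules. The class $\delta\otimes1$ induces a map
$g\colon N[-1]\to N$, and up to sign and shift $(\delta\otimes\nu)_N$ is the composite
of $g$ and $(1\otimes\nu)_N$. The Hochschild cohomology of $k$ is graded commutative
and $2$ is invertible, so $\delta^2=0$. Hence $g$ is not an isomorphism. Since $N[-1]$
is indecomposable, $g$ is not a split epimorphism either.

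By hypothesis $\nu\colon\Pi\to M[2]$ factors stably through a map
$\zeta\colon\Pi\to\Pi[-1]$, and $\Pi[-1]$ is the kernel of $\Pi\otimes\Pi\to\Pi$. All
these bimodules are projective on each side, so we can extend scalars to $k$ and tensor
the factorization with $N$. The result now follows from Lemma \ref{trace}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{four}

It remains to prove part (1). We will show that the class of $\C E_D$ is the twist of a
$U$-equivariant class defined over $\F$.

\begin{lem}\label{base}
Let $A$ be a graded $R$-algebra which is finitely generated as an $R$-module, and let
$E$ and $E'$ be finitely generated graded $A$-modules. The natural maps
$$E\otimes_AA^D\To E^D,\qquad \Hom_A(E,E')^D\To\Hom_{A^D}(E^D,E'^D)$$
are isomorphisms.
\end{lem}

\begin{proof}
Since twisting is exact, a finite presentation reduces us to the case where $E$ is free
on one homogeneous generator. Then, by \eqref{pair}, both maps are filtered maps between
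complete filtered groups which induce isomorphisms on the associated graded groups.
\end{proof}

In particular, shifting the grading of $E$ does not change $E^D$ up to isomorphism.

For a non-empty subset $J\subset\F$ let $X_J\subset\prod_{c\in J}\F[x]$ consist of the
tuples whose constant terms are equal. Let $Y\subset V$ consist of the triples whose
constant terms add up to zero. We call these eight graded $R$-modules the \emph{basic}
modules. The following classification is classical for $D=0$, and the usual argument
works for any $D$.

\begin{lem}\label{classif}
Every object of $\C E_D$ is a direct sum of copies of $R^D$ and of twists of basic
modules. These nine modules have local endomorphism rings.
\end{lem}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $R^D$. It is also an ideal of the larger ring
$R'=X_\F^D\subset V^D$. Let $X$ be an object without free summands, and embed it in a
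free module $F$ with $F/X$ in $\C E_D$. Then $X\subset F\mathfrak m$, so $XR'\subset F$.
The submodule $XR'/X$ of $F/X$ is killed by the non-zero-divisor $x\in\mathfrak m$, so
it is zero and $X$ is an $R'$-module.

The module $\widetilde X=XV^D$ is isomorphic to $\prod_cV_c^{n_c}$ for some $n_c\geq0$.
We have $\widetilde Xx\subset X$ because $V^Dx\subset R'$. Thus $X$ is the preimage of a
subspace $W\subset\prod_ck^{n_c}$ which projects onto each factor. Automorphisms of
$k^{n_c}$ lift to $V_c^{n_c}$. Hence $X$ is determined, compatibly with direct sums, by
$W$ and the kernels of the three projections, and these kernels have zero intersection.
An indecomposable vector space with three subspaces is either a line or a plane with
three distinct lines. The first case gives the modules $X_J^D$ and the second gives
$Y^D$.

A homomorphism between two of the graded modules $R$, $X_J$, $Y$ extends to the
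$V$-modules which they generate. It is therefore multiplication by an element of $V$,
and has no components of negative degree. The endomorphisms of degree zero are the
scalars. The last assertion now follows from Lemma \ref{base}.
\end{proof}

Write $X_c=X_{\{c\}}=R/(v-cu)$ and $X_c'=X_{\F\setminus\{c\}}=R/(f/(v-cu))$. The graded
syzygies of the basic modules are
\begin{equation}\label{syz}
\Omega X_c=X_c'(-1),\quad\Omega X_c'=X_c(-2),\quad
\Omega Y=X_\F(-1),\quad\Omega X_\F=Y(-2).
\end{equation}
The first two are clear. For the third, $Y$ is generated by $u/x$ and $v/x$. The
relations between these generators are the pairs $(qv,-qu)$ with $q\in V[x^{-1}]$ and
$qu,qv\in R$, and the latter condition means that $q\in X_\F$. The fourth follows from
the periodicity $\Omega^2Y=Y(-3)$ of matrix factorizations of a cubic \cite{Ei}.

From now on we put
$$G=R\oplus Y\oplus X_\F(-1)\oplus\bigoplus_{c\in\F}\bigl(X_c\oplus X_c'(-1)\bigr),
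\qquad\Gamma=\End_R(G),\qquad\Pi=\Gamma/\Gamma e\Gamma,$$
where $e$ is the projection onto $R$. The shifts are chosen so that $\Omega$ permutes
the non-free summands of $G$ up to shifts by $0$ or $3$. We give $\Gamma$ and $\Pi$ the
standard action of $U$. The bar complex
$$B=B(\Pi,\Gamma,\Pi),\qquad B_n=\Pi\otimes\Gamma^{\otimes n}\otimes\Pi,$$
carries the diagonal action. As in Section \ref{three}, $\Pi$ has a graded projective
resolution $P$ of length two over $\Gamma$, and the homology of $B$ consists of
$H_0B=\Pi$ and of
$$M=H_2B=\ul{\Hom}_R(G,\Omega G),$$
the group of stable maps. We say that a cochain has \emph{weight} $w$ if it raises
internal degrees by $w$.

\begin{lem}\label{props}
\begin{enumerate}
\item The $\F$-algebra $\Pi$ is finite-dimensional and symmetric.
\item The algebra $U$ acts trivially on $\Pi$ and on $M$.
\item The groups $\Ext^i_{\Pi^e}(\Pi,M)$ vanish in weights greater than $3$.
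\end{enumerate}
\end{lem}

\begin{proof}
Let $L$ and $L'$ be basic modules. A map $L\to L'$ of degree $j\geq2$ is a linear
combination of multiplications by $x^j$ on a single common branch $c$. Such a
multiplication sends $L$ into $R$. It factors through the map $R\to L'$ given by an
element of degree zero whose $c$th component is $1$. Therefore $\ul{\Hom}_R(L,L')$ is
concentrated in degrees $0$ and $1$.

(1) It follows that $\Pi$ is finite-dimensional and does not change if we complete $R$.
By Auslander's duality \cite{Au}, stable maps of maximal Cohen--Macaulay modules over a
complete reduced one-dimensional Gorenstein local ring satisfy
$\ul{\Hom}(L,L')\cong\ul{\Hom}(L',L)^*$, naturally in both variables. So $\Pi$ has a
symmetrizing form $t$.

(2) Let $\varphi\colon L\to L'$ be a homogeneous stable map which is not a multiple of
an identity. We claim that $v\varphi=0$. This is clear if $\varphi$ has degree $1$. If it
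has degree $0$ then $L\neq L'$. For any $\psi\colon L'\to L$ the component of
$\psi\varphi$ of degree zero is a scalar, and it vanishes since $L$ is not a summand of
$L'$. Hence $t(\psi\,v\varphi)=0$ for all $\psi$, which proves the claim.

Thus $v^2\Pi=0$, and $v\Pi_j=0$ for $j\neq0$. By the choice of $G$, the graded
$\F[v]$-module $M$ is a direct sum of summands of $\Pi$ shifted by $0$ or $3$. So
$v^2M=0$, and $vM_j=0$ unless $3$ divides $j$. In both cases an element $m$ of degree $j$
satisfies $v^2m=0$ and $jvm=0$. The standard action on $\Pi$ and $M$ is therefore
trivial. This is the point where characteristic $3$ is needed.

Finally, the action on $M$ induced from $B$ is the standard one. Indeed, give $P$ the
standard action. Then the quasi-isomorphisms
$B\leftarrow B(P,\Gamma,\Pi)\to P\otimes_\Gamma\Pi$ are $U$-linear for the diagonal
action on the middle term and the standard action on the last.

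(3) By \eqref{syz} and the first paragraph, $\ul{\Hom}_R(L,L')$ lies in degrees $\geq0$
and $\ul{\Hom}_R(L,\Omega L')$ lies in degrees $\leq3$. The groups in question are
computed by the Hochschild complex of the stable category of basic modules. Its cochains
send composable maps $L_0\to\cdots\to L_i$ to $\ul{\Hom}_R(L_0,\Omega L_i)$, so they
have weight at most $3$. Shifting the objects does not change the weight of a cochain.
\end{proof}

By (2), $\Pi^D=k\otimes\Pi$ as a ring and $M^D=k\otimes M$ as a bimodule. Neither depends
on $D$. Moreover $B$ is a complex of graded $U\otimes\Pi^e$-modules, and it has a
$k$-invariant of weight zero
$$\widetilde\kappa\in\Ext^3_{U\otimes\Pi^e}(\Pi,M).$$
By Lemma \ref{classif}, Section \ref{three} applies to $\C E_D$ and the object $G^D$.

\begin{lem}\label{class}
The stable endomorphism ring of $G^D$ is $\Pi^D$, and the associated complex of bimodules
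is quasi-isomorphic to $B^D$. Hence the class of $\C E_D$ is the twist
$$\widetilde\kappa^D\in\Ext^3_{(k\otimes\Pi)^e}(k\otimes\Pi,k\otimes M).$$
\end{lem}

\begin{proof}
By Lemma \ref{base} the endomorphism ring of $G^D$ is $\Gamma^D$, and the two-sided ideal
$(\Gamma e\Gamma)^D=\Gamma e\Gamma^D$ is generated by $e$. This proves the first
assertion. Consider the chain maps
$$B\otimes k=B(\Pi,\Gamma,\Pi^D)\To B(\Pi^D,\Gamma^D,\Pi^D)\To B^D.$$
The second is given by \eqref{pair} and is a map of $\Pi^D$-bimodules. The first is a
quasi-isomorphism because $P\otimes_\Gamma\Gamma^D=P^D$ is a resolution of $\Pi^D$. The
composite is $\beta\otimes b\mapsto\beta b$. It induces the identifications
$\Pi\otimes k=\Pi^D$ and $M\otimes k=M^D$ on homology. So the second map is a
quasi-isomorphism.
\end{proof}

The algebra $U$ is $\F[\theta_1,\theta_3,\theta_9,\dots]$ modulo the cubes of the
variables. Each variable $\theta_{3^i}$ contributes to $\Ext^*_U(\F,\F)$ an exterior
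generator $\lambda_{3^i}$ of cohomological degree $1$ and weight $-3^i$, and a polynomial
generator of cohomological degree $2$ and weight $-3^{i+1}$. In weights $\geq-3$ we
therefore have the basis
$$1,\qquad\lambda_1,\qquad\lambda_3,\qquad\beta,$$
where $\beta$ is the polynomial generator belonging to $\theta=\theta_1$. Twisting gives a
homomorphism $\Ext^*_U(\F,\F)\to\Ext^*_{k^e}(k,k)$.

\begin{lem}\label{beta}
We have $\beta^D=0$.
\end{lem}

\begin{proof}
Let $A_n=k[\theta]/(\theta^n)$. For $n\leq3$ the twist of the $U$-module
$\F[\theta]/(\theta^n)$ is $A_n$, with $k$ acting on the right through the ring
homomorphism
$$\tau\colon k\To A_3,\qquad\tau(b)=b+D(b)\theta+\tfrac12D^2(b)\theta^2.$$
Up to a unit, $\beta^D$ is the Yoneda product of the two extensions
$$k\rightarrowtail A_3\twoheadrightarrow A_2,\qquad
A_2\stackrel{\theta}\rightarrowtail A_3\twoheadrightarrow k.$$
The field $k$ is formally smooth over the perfect field $\F$, so $\tau$ lifts to $A_4$.
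This makes $k\rightarrowtail A_4\twoheadrightarrow A_3$ an extension of $k$-bimodules. Its
pullback along $\theta\colon A_2\to A_3$ is the first extension above, so the Yoneda
product vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
By Lemma \ref{props} (2) and the K\"unneth formula,
$$\Ext^*_{U\otimes\Pi^e}(\Pi,M)\cong\Ext_U^*(\F,\F)\otimes\Ext^*_{\Pi^e}(\Pi,M).$$
The class $\widetilde\kappa$ has weight zero. By Lemma \ref{props} (3) it has the form
$$\widetilde\kappa=1\otimes\kappa+\lambda_1\otimes\nu_1+\lambda_3\otimes\nu_3
+\beta\otimes\mu,$$
where $\kappa$, $\nu_i$ and $\mu$ have cohomological degrees $3$, $2$ and $1$. If $W$ is a
graded $U$-module and $E$ is a finite-dimensional graded bimodule with trivial $U$-action,
then $(W\otimes E)^D=W^D\otimes E$. Thus twisting preserves external products, and by Lemma
\ref{beta}
$$\widetilde\kappa^D=1\otimes\kappa+\lambda_1^D\otimes\nu_1+\lambda_3^D\otimes\nu_3.$$
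For $D=0$ the twist does not involve the action of $U$, so the class of $\C E_0$ is
$1\otimes\kappa$.

Let $\overline\Pi$ be the quotient of $\Pi$ by its radical. By \eqref{conf} and Lemma
\ref{class}, applied to the field $\F$ with the zero derivation, the complex
$\overline\Pi\lo_\Pi B\lo_\Pi\overline\Pi$ has bounded homology. As $\F$ is perfect,
$\overline\Pi{}^e$ is the quotient of $\Pi^e$ by its radical. So the minimal projective
resolution of $B$ over $\Pi^e$ is bounded. Therefore $\kappa\colon\Pi\to M[3]$ is an
isomorphism in the stable category of bimodules. Corollary \ref{invisible} now gives
$$(\widetilde\kappa^D)_N=(1\otimes\kappa)_N$$
for every finitely generated $k\otimes\Pi$-module $N$. By Lemmas \ref{class} and
\ref{heller}, the triangulated categories $\Ho\C E_D$ and $\Ho\C E_0$ are equivalent.
\end{proof}

\appendix

\section{The groups $K_n$ for $n\geq2$}\label{app}

Here we complete the proof of Corollary \ref{all}. The method is Schlichting's \cite{Sc},
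and the case $n=4$ is his example.

Let $k$ now be any field, and let $S$ be a local ring with residue field $k$ whose maximal
ideal is generated by a central element $\varepsilon\neq0$ with $\varepsilon^2=0$. The
category $\md S$ of finitely generated modules is a Frobenius category. Its stable category
consists of the finite-dimensional $k$-vector spaces, with the identity as suspension and
the split triangles. So it depends only on $k$. Let $\rho\colon K_*(S)\to K_*(k)$ be the
reduction map. By d\'evissage and additivity, \eqref{loc} becomes
\begin{equation}\label{seq}
K_n(S)\stackrel{2\rho}\To K_n(k)\To K_n(\md S)\To K_{n-1}(S)\stackrel{2\rho}\To K_{n-1}(k).
\end{equation}

\subsection*{The case $n=2$}Let $k=\F_2(s,t)$. For $S=k[\varepsilon]$ the group $K_2(\md S)$ is an extension of
$1+k\varepsilon$ by $K_2(k)/2$. Each element $1+b\varepsilon$ is defined over the subfield
$k'=\F_2(b)$, and $K_2(k')/2=0$. By naturality it has a lift killed by $2$. Hence
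$K_2(\md k[\varepsilon])$ is killed by $2$.

Now let $S=k\oplus k\varepsilon$ with the product
$a*b=ab+\partial_s(a)\partial_t(b)\varepsilon$ for $a,b\in k$. Dividing $GL(S)$ by the
matrices $1+\varepsilon A$ with $A$ of trace zero gives a central extension of $GL(k)$ by
$k$. It defines a homomorphism $K_2(k)=H_2(E(k))\to k$ which vanishes on the image of
$\rho$. The symbol $\{s,t\}$ is represented by the commuting matrices
$\operatorname{diag}(s,s^{-1},1)$ and $\operatorname{diag}(t,1,t^{-1})$. Their diagonal
lifts have commutator $\operatorname{diag}(1+\varepsilon/st,1,1)$, so $\{s,t\}$ is not in
the image of $\rho$. Since $K_2(k)$ has no $2$-torsion \cite{Su}, the element $2\{s,t\}$ is
not in the image of $2\rho$. By \eqref{seq}, $K_2(\md S)$ is not killed by $2$.

\subsection*{The case $n=3$}
Let $k=\F_2$. Then $K_2(k)=0$, and $2\rho$ maps onto $K_3(k)=\Z/3$, so
$K_3(\md S)=K_2(S)$. This group is $\Z/2$ for $S=\Z/4$ and zero for
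$S=\F_2[\varepsilon]$, see \cite{DS}.

\subsection*{The case $n\geq4$}
Let $p>n$ be a prime, $r=n-4$ and $k=\F_p(s_1,\dots,s_r)$. The group $K_3(\Z/p^2)$ has an
element of order $p^2$ \cite{EF}. By \eqref{seq} it is the boundary of an element
$\xi\in K_4(\md\Z/p^2)$ of the same order. Let $S$ be the localization of
$\Z/p^2[s_1,\dots,s_r]$ at the ideal $(p)$. The product
$\xi\cdot\{s_1,\dots,s_r\}\in K_n(\md S)$ also has order $p^2$. Indeed, we recover the
boundary of $\xi$, up to sign, from the boundary of this product by mapping $S$ to
$\Z/p^2((s_1))\cdots((s_r))$ and taking iterated residues.

On the other hand, after localizing at $p$, the sequence \eqref{seq} identifies
$K_n(\md k[\varepsilon])$ with the relative group
$K_{n-1}(k[\varepsilon],(\varepsilon))$. By Hesselholt and Madsen \cite{HM}, since $p$ is
odd, this is a quotient of the sum of big de Rham--Witt groups
$\bigoplus_{m\geq1}\mathbf W_{2m}\Omega_k^{n-2m}$. The sum is killed by $p$ because
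$2m\leq n<p$. Hence $K_n(\md k[\varepsilon])$ has no element of order $p^2$.

\begin{thebibliography}{MTW}

\bibitem[Am]{Am} C.~Amiot, \emph{On the structure of triangulated categories with finitely many indecomposables}, Bull. Soc. Math. France \textbf{135} (2007).

\bibitem[Au]{Au} M.~Auslander, \emph{Functors and morphisms determined by objects}, Representation theory of algebras, Lecture Notes in Pure and Appl. Math. 37, Dekker, 1978.

\bibitem[Ba]{Ba} C.~Barwick, \emph{On exact $\infty$-categories and the Theorem of the Heart}, Compos. Math. \textbf{151} (2015).

\bibitem[Bu]{Bu} R.-O.~Buchweitz, \emph{Maximal Cohen--Macaulay modules and Tate cohomology}, Math. Surveys Monogr. 262, Amer. Math. Soc., 2021.

\bibitem[CN]{CN} D.-C.~Cisinski and A.~Neeman, \emph{Additivity for derivator $K$-theory}, Adv. Math. \textbf{217} (2008).

\bibitem[DS]{DS} R.~K.~Dennis and M.~R.~Stein, \emph{$K_2$ of discrete valuation rings}, Adv. Math. \textbf{18} (1975).

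\bibitem[Ei]{Ei} D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980).

\bibitem[EF]{EF} L.~Evens and E.~M.~Friedlander, \emph{On $K_*(\Z/p^2\Z)$ and related homology groups}, Trans. Amer. Math. Soc. \textbf{270} (1982).

\bibitem[Ga]{Ga} G.~Garkusha, \emph{Systems of diagram categories and $K$-theory I, II}, arXiv:math/0401062 and arXiv:math/0401433.

\bibitem[He]{He} A.~Heller, \emph{Stable homotopy categories}, Bull. Amer. Math. Soc. \textbf{74} (1968).

\bibitem[HM]{HM} L.~Hesselholt and I.~Madsen, \emph{On the $K$-theory of nilpotent endomorphisms}, Contemp. Math. \textbf{271} (2001).

\bibitem[LV]{LV} H.~Li and F.~Van Oystaeyen, \emph{Zariskian filtrations}, Kluwer, 1996.

\bibitem[Li]{Li} M.~Linckelmann, \emph{On graded centres and block cohomology}, Proc. Edinb. Math. Soc. \textbf{52} (2009).

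\bibitem[Lu]{Lu} J.~Lurie, \emph{Higher topos theory}, Ann. of Math. Stud. 170, Princeton Univ. Press, 2009.

\bibitem[Ma]{Ma} G.~Maltsiniotis, \emph{La $K$-th\'eorie d'un d\'erivateur triangul\'e}, Contemp. Math. \textbf{431} (2007).

\bibitem[Mu1]{Mu} F.~Muro, \emph{Maltsiniotis's first conjecture for $K_1$}, Int. Math. Res. Not. (2008), arXiv:0707.1892.

\bibitem[Mu2]{Mu2} F.~Muro, \emph{Enhanced finite triangulated categories}, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem[MR]{MR} F.~Muro and G.~Raptis, \emph{A note on $K$-theory and triangulated derivators}, Adv. Math. \textbf{227} (2011).

\bibitem[MT]{MT} F.~Muro and A.~Tonks, \emph{The $1$-type of a Waldhausen $K$-theory spectrum}, Adv. Math. \textbf{216} (2007).

\bibitem[MTW]{MTW} F.~Muro, A.~Tonks and M.~Witte, \emph{On determinant functors and $K$-theory}, Publ. Mat. \textbf{59} (2015).

\bibitem[Ne]{Ne} A.~Neeman, \emph{The $K$-theory of triangulated categories}, Handbook of $K$-theory, Springer, 2005.

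\bibitem[Qu]{Qu} D.~Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973.

\bibitem[Ra]{Ra} G.~Raptis, \emph{Higher homotopy categories, higher derivators, and $K$-theory}, Forum Math. Sigma \textbf{10} (2022).

\bibitem[RV]{RV} A.~Rizzardo and M.~Van den Bergh, \emph{A note on non-unique enhancements}, Proc. Amer. Math. Soc. \textbf{147} (2019).

\bibitem[Sc1]{Sc} M.~Schlichting, \emph{A note on $K$-theory and triangulated categories}, Invent. Math. \textbf{150} (2002).

\bibitem[Sc2]{Sc2} M.~Schlichting, \emph{Negative $K$-theory of derived categories}, Math. Z. \textbf{253} (2006).

\bibitem[Su]{Su} A.~A.~Suslin, \emph{Torsion in $K_2$ of fields}, $K$-Theory \textbf{1} (1987).

\bibitem[Wa]{Wa} F.~Waldhausen, \emph{Algebraic $K$-theory of spaces}, Lecture Notes in Math. 1126, Springer, 1985.

\end{thebibliography}
\end{document}
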